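\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pl}{\mathbb{P}^1}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ex}{\mathbf{e}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Hilbert's twenty-first problem for reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Hilbert's twenty-first problem for an arbitrary connected complex reductive group $G$: which $G$-valued representations of the fundamental group of a punctured sphere come from Fuchsian systems with residues in the Lie algebra of $G$? First, using the vector building of $G$, we prove that all completely reducible representations do, as do all representations whose local monodromies avoid an explicit resonance condition. Second, we bound the codimension of the set of counterexamples. For a simply connected almost simple group of rank $\ell$ and $m$ punctures, it lies between $\kappa(m-2)+1$ and $\kappa(m-2)+2\ell$, where $\kappa=2\ell$ in the classical types and $\kappa=6,16,20,30,58$ in types $G_2,F_4,E_6,E_7,E_8$. We also classify the groups for which no counterexample exists.
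\end{abstract}

\maketitle

\section{Introduction}\label{S:I}

In 1900, as the twenty-first of his problems, Hilbert asked for a linear differential equation of Fuchsian type with prescribed singular points and monodromy. For several decades the version for systems was thought to have been settled by Plemelj \cite{Ple}, whose argument in fact requires one of the local monodromies to be diagonalizable. Dekkers \cite{Dek} showed that the answer is always positive in dimension two. Bolibrukh then found counterexamples in every dimension $n\geq3$ (see \cite{Bol90}, \cite{AB}), and shortly afterwards Bolibrukh \cite{Bol92} and Kostov \cite{Kos92} proved that no counterexample is irreducible. All of these theorems concern the group $\mathrm{GL}_n$. In this paper we treat the problem for all reductive groups.

Let $G$ be a connected reductive group over $\C$ with Lie algebra $\fg$, and let $\Sigma=\{a_1,\ldots,a_m\}\subset\Pl$ with $m\geq2$. We may assume that $\infty\notin\Sigma$. A representation $\rho\colon\pi_1(\Pl\setminus\Sigma)\to G$ is given by its local monodromies $M_1,\ldots,M_m$, which satisfy $M_1\cdots M_m=1$, so the representations form the variety $G^{m-1}$. We call $\rho$ \emph{Fuchsian} if it is the monodromy of a $G$-valued solution of a system
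\begin{equation}\label{E:F}
\frac{dY}{dz}=\Bigl(\sum_{j=1}^m\frac{A_j}{z-a_j}\Bigr)Y,\qquad A_j\in\fg,\quad\sum_jA_j=0.
\end{equation}

The question cannot be reduced to the classical one by embedding $G$ in $\mathrm{GL}_n$, because the residues obtained in this way need not lie in $\fg$. For instance, if $u\in\mathrm{SL}_2$ is a nontrivial unipotent element, then the triple $(-u,-u,u^{-2})$ is Fuchsian for $\mathrm{GL}_2$ but not for $\mathrm{SL}_2$ (see Proposition~\ref{P:neg}). Systems with values in a Lie group were considered by Giorgadze \cite{Gio}, and the local theory for reductive groups is due to Babbitt--Varadarajan \cite{BV} and Boalch \cite{Boa}. As far as we know, the global existence question has not been answered for general $G$, even for irreducible $\rho$.

Our first result gives conditions for solvability. For a cocharacter $\xi$ of $G$, let $P_\xi$ be the parabolic subgroup of those $g\in G$ for which $\bar g=\lim_{t\to0}\xi(t)g\xi(t)^{-1}$ exists. We say that $g$ is \emph{$\xi$-balanced} if $g\in P_\xi$ and $\xi$ takes values in the derived subgroup of $Z_G(s)^\circ$, where $s$ is the semisimple part of $\bar g$. For $\mathrm{GL}_n$, this means that $g$ preserves the weighted flag defined by $\xi$, and that the weights add up to zero on every generalized eigenspace of $g$.

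\begin{thm}\label{T:1}
Let $G$ be a connected complex reductive group. A representation $\rho\colon\pi_1(\Pl\setminus\Sigma)\to G$ is Fuchsian in each of the following cases:

\noindent{\rm (1)} the Zariski closure of its image is reductive (for example, $\rho$ is irreducible);

\noindent{\rm (2)} one of the $M_j$ is semisimple;

\noindent{\rm (3)} there is no nontrivial cocharacter $\xi$ for which all the $M_j$ are $\xi$-balanced.
\end{thm}

Here \emph{irreducible} means that the image lies in no proper parabolic subgroup. Parts (1) and (2) extend the theorems of Bolibrukh--Kostov and of Plemelj. They hold even when some $M_j$ lie outside the image of the exponential map.

Second, we measure the set of counterexamples, a question studied for $\mathrm{GL}_n$ by Kostov \cite{Kos07}. For an almost simple group $G$ of rank $\ell$, define $\kappa$ by the table
$$
\begin{array}{c|cccccc}
\text{type}&A_\ell,\,B_\ell,\,C_\ell,\,D_\ell&G_2&F_4&E_6&E_7&E_8\\\hline
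\kappa&2\ell&6&16&20&30&58
\end{array}
$$
Let $c(G,\Sigma)$ be the codimension in $G^{m-1}$ of the Zariski closure of the set of non-Fuchsian representations, with $c(G,\Sigma)=\infty$ if this set is empty.

\begin{thm}\label{T:2}
Let $G$ be an almost simple group of rank $\ell$.

\noindent{\rm (1)} We have $c(G,\Sigma)\geq\kappa(m-2)+1$, with equality for $G=\mathrm{Sp}_{2\ell}$.

\noindent{\rm (2)} If $G$ is not an adjoint group of type $A_\ell$, $C_\ell$ $(\ell\geq3)$ or $D_\ell$, then
$$c(G,\Sigma)\leq\kappa(m-2)+2\ell.$$
\end{thm}

Thus, outside three families of adjoint groups, the codimension is determined up to an error that does not depend on the number of poles. For those three families we prove only the lower bound. The conditions of Theorem~\ref{T:1} are sufficient but not necessary; already for $\mathrm{GL}_3$, solvability can depend on the position of the poles \cite{AB}. Finally, we show that the problem has no counterexamples at all precisely when the center of $G$ is connected and all simple factors of $G$ are of type $A_1$ (Theorem~\ref{T:class}).

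The plan of the existence proof goes back to Bolibrukh: bound the splitting type of a logarithmic extension, and then remove it by a modification at one pole. The use of stable extensions for reducible representations is also his (see \cite{Bol01}, \cite{Mal}; cf.\ \cite{EV}). We carry this out for principal bundles, using the description of extensions by filtrations due to Simpson \cite{Sim} and Boalch \cite{Boa}. A convexity argument in the building then shows that if the plan fails, the monodromy group fixes a vector $\xi$ for which every $M_j$ is balanced.

\section{The vector building and logarithmic extensions}\label{S:B}

Throughout, $B=TU$ is a Borel subgroup of $G$, with maximal torus $T$ and unipotent radical $U$. We write $\Phi$ for the root system and $W$ for the Weyl group. The lattice $X_*(T)$ is viewed inside $\ft=\mathrm{Lie}(T)$ as the kernel of $\ex(\tau)=\exp(2\pi i\tau)$. Its real span is $\ft_\R$, and $\re\tau\in\ft_\R$ denotes the real part of $\tau\in\ft$. For a semisimple $s\in G$ we put $G_s=Z_G(s)^\circ$. If $s\in T$, the root system of $G_s$ is $\Phi_s=\{\beta\in\Phi\mid\beta(s)=1\}$. We fix the trace form $\langle\cdot,\cdot\rangle$ of a faithful representation of $G$. It is positive definite on $\ft_\R$ and rational on $X_*(T)$.

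\vskip1mm

\noindent{\bf 2.1. The vector building.} (See \cite[Ch.~2, \S2]{MFK} and \cite{Cor}.) An element $\xi\in\fg$ conjugate to an element of $\ft_\R$ defines a parabolic subgroup $P_\xi$, whose Lie algebra $\mathfrak p_\xi$ is the sum of the nonnegative eigenspaces of $\operatorname{ad}\xi$. The \emph{vector building} $\mathcal V$ is the set of such elements modulo the relation $\xi\sim\Ad(p)\xi$ for $p\in P_\xi$. The group $G$ acts on $\mathcal V$, and the stabilizer of $\xi$ is $P_\xi$.

Every maximal torus $T'$ gives an \emph{apartment} $\ft'_\R\subset\mathcal V$, which consists of the $\xi$ with $T'\subset P_\xi$. Any two vectors $\xi,\eta$ lie in a common apartment. The sum $\xi+\eta$ and the product $\langle\xi,\eta\rangle$ computed there do not depend on the apartment, and are compatible with the action of $G$. A vector is \emph{rational} if a positive integer multiple of it is represented by a cocharacter. The following standard inequality expresses the convexity of Busemann functions on $\mathcal V$.

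\begin{lemma}\label{L:conv}
For $\xi,\eta\in\mathcal V$ and rational $\lambda\in\mathcal V$, we have $\langle\xi+\eta,\lambda\rangle\geq\langle\xi,\lambda\rangle+\langle\eta,\lambda\rangle$.
\end{lemma}

\begin{proof}
For some $n>0$ there is an irreducible representation of $G$ with a vector $v$ that spans a $P_\lambda$-stable line of weight $n\langle\lambda,\cdot\rangle$. The smallest eigenvalue of $\xi$ that occurs in $v$ depends only on the class of $\xi$ in $\mathcal V$. Computing in an apartment that contains $\xi$ and $\lambda$, we find that it equals $n\langle\xi,\lambda\rangle$. Hence, on any apartment, $\langle\cdot,\lambda\rangle$ is a minimum of finitely many linear forms.
\end{proof}

\begin{lemma}\label{L:lin}
Let $s\in G$ be semisimple, let $B'=T'U'$ be a Borel subgroup of $G_s$, and set
$$\mathcal C=\{\lambda\in\ft'_\R\mid\beta(\lambda)\geq0\ \text{for all roots }\beta\text{ of }B'\}.$$
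Then $U'$ fixes $\mathcal C\subset\mathcal V$ pointwise. If $s$ fixes $\xi\in\mathcal V$, there is $b\in U'$ such that $\xi'=b^{-1}\xi$ lies in $\ft'_\R$. Consequently, $\langle\xi,\lambda\rangle=\langle\xi',\lambda\rangle$ for all $\lambda\in\mathcal C$.
\end{lemma}

\begin{proof}
For $\lambda\in\mathcal C$ we have $U'\subset P_\lambda$. If $s\in P_\xi$, then $s$ lies in a maximal torus of $P_\xi$. So $\xi$ has a representative in $\mathrm{Lie}(G_s)$, and $P_\xi\cap G_s$ is parabolic in $G_s$. It therefore contains a maximal torus of $B'$, which has the form $bT'b^{-1}$ with $b\in U'$.
\end{proof}

\vskip1mm

\noindent{\bf 2.2. Logarithmic extensions.} A representation $\rho$ defines a flat principal $G$-bundle on $\Pl\setminus\Sigma$. It comes with a multivalued horizontal section $f$, whose chosen branch near $a_j$ is continued to $fM_j$ around $a_j$. A \emph{logarithmic extension} is a holomorphic $G$-bundle on $\Pl$ that extends this bundle and on which the connection has at most simple poles. Thus $\rho$ is Fuchsian if and only if it has a logarithmic extension that is trivial as a holomorphic bundle.

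Let $M=su$ be the Jordan decomposition of a local monodromy, put $N=(2\pi i)^{-1}\log u$, and let $t$ be a local coordinate at the corresponding point. An \emph{admissible triple} $(T',B',\tau)$ for $M$ consists of a Borel subgroup $B'$ of $G_s$ containing $u$, a maximal torus $T'\subset B'$, and an element $\tau\in\ft'$ such that
$$\ex(\tau)=s\qquad\text{and}\qquad\beta(\tau)\geq0\ \text{ for all roots }\beta\text{ of }B'.$$
The numbers $\beta(\tau)$ are integers, because $\beta(s)=1$. The section
\begin{equation}\label{E:frame}
e_\tau=f\,t^{-N}t^{-\tau}
\end{equation}
is single-valued. If $N=\sum N_\beta$ is the decomposition into root vectors, the connection form in the frame $e_\tau$ is
\begin{equation}\label{E:form}
\Bigl(\tau+\sum_\beta t^{\beta(\tau)}N_\beta\Bigr)\frac{dt}{t}.
\end{equation}
Given admissible triples $(T_j,B_j,\tau_j)$ for all the $M_j$, we declare the $e_{\tau_j}$ to be holomorphic frames at the $a_j$. This defines a logarithmic extension $E(\tau_1,\ldots,\tau_m)$.

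Every logarithmic extension is of this form. Indeed, by the local normal form theorem (\cite{BV}, \cite[\S3]{Boa}), a germ of a logarithmic connection is given in a suitable holomorphic frame by $(\tau+\sum_{k\geq0}t^kN_k)\,dt/t$, where $\tau$ is semisimple, $N_0$ is nilpotent, and $[\tau,N_k]=kN_k$. Choose a Borel subgroup of $Z_G(\tau)$ whose Lie algebra contains $N_0$, and a maximal torus $T'$ in it. Adjoining the root subgroups with $\beta(\tau)\in\Z_{>0}$ gives a Borel subgroup $B'$ of $G_{\ex(\tau)}$. With $N=\sum N_k$, the function $t^\tau t^N$ is a solution. After a constant change of frame we obtain \eqref{E:frame}.

\vskip1mm

\noindent{\bf 2.3. Degrees.} For rational $\xi\in\mathcal V$, the linear form $\langle\xi,\cdot\rangle$ on $\mathfrak p_\xi$ equals $\frac1n d\chi$ for some $n>0$ and some character $\chi$ of $P_\xi$. The \emph{$\xi$-degree} of a $P_\xi$-bundle on $\Pl$ is $1/n$ times the degree of the line bundle associated with $\chi$. A reduction of the trivial $G$-bundle to $P_\xi$ has $\xi$-degree $\leq0$, since a highest weight vector embeds this line bundle in a trivial vector bundle.

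\begin{prop}\label{P:deg}
Let $\xi\in\mathcal V$ be rational and fixed by all the $M_j$. Then the reduction $fP_\xi$ extends to a reduction of $E(\tau_1,\ldots,\tau_m)$, and its $\xi$-degree is $\sum_j\langle\xi,\re\tau_j\rangle$.
\end{prop}

\begin{proof}
We work at one of the points and drop the index. Both $s$ and $u$ lie in $P_\xi$. Take $b$ and $\xi'$ as in Lemma~\ref{L:lin}, and put $\sigma=\Ad(b)\tau\in\mathfrak p_\xi$. Since $\ex(\sigma)=s$, the section $e'=ft^{-N}t^{-\sigma}$ is single-valued, and it lies in $fP_\xi$. We have
$$e'=e_\tau\cdot(t^\tau bt^{-\tau})\,b^{-1},$$
and $t^\tau bt^{-\tau}$ is holomorphic at $t=0$ by admissibility. So $e'$ is a holomorphic frame, and the reduction extends.

In the line bundle associated with $\chi$, the section $f$ gives a nowhere vanishing multivalued section with constant multipliers. Near our point it equals $t^{n\langle\xi',\tau\rangle}$ times a local generator. By the residue theorem, the degree is the sum of these exponents over all the $a_j$. It remains to take real parts and to note that $\re\tau\in\mathcal C$.
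\end{proof}

\section{Some auxiliary results on bundles over the projective line}

By Grothendieck's theorem \cite{Gro}, every holomorphic $G$-bundle $E$ on $\Pl$ has a reduction $E_T$ to $T$. The line bundle attached to a character $\chi$ of $T$ has degree $\chi(\mu)$ for a certain $\mu\in X_*(T)$. After changing $E_T$ by an element of $W$, we may assume that $\mu$ is dominant. We then call $\mu$ the \emph{type} of $E$.

Our first lemma is the form that Bolibrukh's permutation lemma takes for principal bundles. For $\mathrm{GL}_n$, see \cite{AB}, and also \cite{CC}, where it is interpreted in the affine building.

\begin{lemma}\label{L:mod}
Let $E$ have type $\mu$. Let $e$ be a holomorphic frame of $E$ near a point $a$, and let $t$ be a local coordinate at $a$. Then there is $\nu\in W\mu$ with the following property: the bundle $E'$ that agrees with $E$ away from $a$ and has $et^\nu$ as a frame at $a$ is trivial.
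\end{lemma}

\begin{proof}
Write $e=e_0h$, where $e_0$ is a local section of $E_T$ and $h$ is a holomorphic germ with values in $G$. Let $B^-$ be the Borel subgroup opposite to $B$. By the Bruhat decomposition, the open sets $UB^-\dot w$, $w\in W$, cover $G$. So $h=vb\dot w$ for some $w$ and some holomorphic germs $v$ and $b$ with values in $U$ and $B^-$. For $\nu=w^{-1}\mu$ we get
$$et^\nu=e_0\,v\,t^\mu\cdot(t^{-\mu}bt^\mu)\,\dot w.$$
Since $\mu$ is dominant, $t^{-\mu}bt^\mu$ is holomorphic, and hence $e_0vt^\mu$ is a frame of $E'$. It lies in the reduction $E_TB$, which therefore extends to a reduction of $E'$ to $B$. For this reduction, the line bundle attached to any character $\chi$ has degree $\chi(\mu)-\chi(\mu)=0$. Thus $E'$ reduces to $U$, and it is trivial because $H^1(\Pl,\mathcal O)=0$.
\end{proof}

For a simple root $\alpha$, let $\varpi_\alpha$ be the corresponding fundamental coweight, taken in the span of the coroots. The $G$-conjugates of the $\varpi_\alpha$ in $\mathcal V$ will be called \emph{vertices}.

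\begin{lemma}\label{L:type}
Let $\mu$ be the type of $E=E(\tau_1,\ldots,\tau_m)$. Assume that $\sum_j\langle\xi,\re\tau_j\rangle<0$ for every vertex $\xi$ fixed by all the $M_j$. Then $\alpha(\mu)\leq m-2$ for every simple root $\alpha$.
\end{lemma}

\begin{proof}
Suppose that $\alpha(\mu)>m-2$, and let $P=P_{\varpi_\alpha}$. The connection form, taken in local sections of the reduction $E_TP$ and reduced modulo $\mathrm{Lie}(P)$, is a global section of
$$E_T\bigl(\fg/\mathrm{Lie}(P)\bigr)\otimes\Omega^1(\Sigma)\simeq\bigoplus_\gamma\mathcal O\bigl(m-2-\gamma(\mu)\bigr).$$
Here $\gamma$ runs over the positive roots that involve $\alpha$. All the summands have negative degree, so the section vanishes and the reduction is horizontal. Over $\Pl\setminus\Sigma$ it therefore equals $fgP$ for some $g\in G$, and the vertex $\xi=g\varpi_\alpha$ is fixed by the $M_j$. Proposition~\ref{P:deg} now gives
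$$\sum_j\langle\xi,\re\tau_j\rangle=\langle\varpi_\alpha,\mu\rangle\geq0,$$
which contradicts our assumption.
\end{proof}

\section{Existence of Fuchsian systems}

Let $H$ be the image of $\rho$, and let $M_j=s_ju_j$ be the Jordan decompositions. For each $j$, fix a Borel subgroup $B_j$ of $G_{s_j}$ containing $u_j$ and a maximal torus $T_j\subset B_j$. Let $\mathcal C_j\subset\ft_{j,\R}$ be the cone of Lemma~\ref{L:lin}, and let $\Xi$ be the set of vertices fixed by $H$.

\begin{prop}\label{P:stable}
Suppose that there are $\lambda_j\in\mathcal C_j$ with $\sum_j\langle\xi,\lambda_j\rangle<0$ for all $\xi\in\Xi$. Then $\rho$ is Fuchsian.
\end{prop}

\begin{proof}
By Lemma~\ref{L:lin}, for $\xi\in\Xi$ the function $\sum_j\langle\xi,\lambda_j\rangle$ on $\prod\mathcal C_j$ is the restriction of a rational linear form
$$L_\xi(\lambda_1,\ldots,\lambda_m)=\sum_j\langle\xi'_j,\lambda_j\rangle,$$
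where $\xi'_j$ is a vertex in $\ft_{j,\R}$. An apartment has finitely many vertices, so only finitely many forms $L_\xi$ occur. We may therefore perturb the $\lambda_j$ so that they are rational and $\beta(\lambda_j)>0$ for all roots $\beta$ of $B_j$. Neither the roots nor the $L_\xi$ depend on the components of the $\lambda_j$ in the center of $\fg$. After removing these components and rescaling, we may assume that $\lambda_j\in X_*(T_j)\cap[\fg,\fg]$.

Choose $\tau_j^0\in\ft_j$ with $\ex(\tau_j^0)=s_j$, and put $\tau_j^n=\tau_j^0+n\lambda_j$. For large $n$, the triples $(T_j,B_j,\tau_j^n)$ are admissible and every $L_\xi$ is negative at $(\re\tau_j^n)_j$. Let $\mu_n$ be the type of $E_n=E(\tau_1^n,\ldots,\tau_m^n)$, computed with $T=T_1$. Lemma~\ref{L:type} gives $0\leq\alpha(\mu_n)\leq m-2$ for all simple $\alpha$. For a character $\chi$ of $G$, the residue theorem gives $\chi(\mu_n)=\sum_jd\chi(\tau_j^0)$, which is independent of $n$. Hence the $\mu_n$ lie in a finite set.

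Apply Lemma~\ref{L:mod} to $E_n$ and the frame $e_{\tau_1^n}$ at $a_1$. We obtain $\nu_n\in W\mu_n$ such that the frame
$$e_{\tau_1^n}\,t^{\nu_n}=e_{\tau_1^n-\nu_n}$$
yields a trivial bundle. The $\nu_n$ are bounded, whereas $\beta(\tau_1^n)\to+\infty$ for every root $\beta$ of $B_1$. So, for large $n$, the triple $(T_1,B_1,\tau_1^n-\nu_n)$ is still admissible, and this trivial bundle is a logarithmic extension.
\end{proof}

When the hypothesis of Proposition~\ref{P:stable} fails, we obtain a fixed vector with a strong positivity property.

\begin{prop}\label{P:fixed}
Suppose that $\rho$ is not Fuchsian and that $H$ lies in no proper Levi subgroup of $G$. Then $H$ fixes a nonzero rational vector $\xi\in\mathcal V$ such that $\langle\xi,\lambda\rangle\geq0$ for all $j$ and all $\lambda\in\mathcal C_j$.
\end{prop}

\begin{proof}
By Proposition~\ref{P:stable}, the finitely many forms $L_\xi$, $\xi\in\Xi$, are nowhere simultaneously negative on the rational polyhedral cone $\prod\mathcal C_j$. In particular, $\Xi\neq\emptyset$. By Farkas' lemma there are $k\geq1$, vertices $\xi_1,\ldots,\xi_k\in\Xi$, and positive rational numbers $c_1,\ldots,c_k$ such that $\sum_qc_qL_{\xi_q}\geq0$ on this cone.

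Define rational vectors $\eta_1=c_1\xi_1$ and $\eta_q=\eta_{q-1}+c_q\xi_q$. They are fixed by $H$. If $\eta_q=0$ for some $q>1$, then $H$ fixes both $\xi_q$ and its negative in some apartment. It then lies in the intersection of two opposite proper parabolic subgroups, which is a proper Levi subgroup. This is excluded, so $\xi=\eta_k$ is nonzero.

For rational $\lambda_j\in\mathcal C_j$, repeated use of Lemma~\ref{L:conv} gives
$$\sum_j\langle\xi,\lambda_j\rangle\geq\sum_qc_qL_{\xi_q}(\lambda_1,\ldots,\lambda_m)\geq0.$$
Taking all but one of the $\lambda_j$ to be zero, we obtain the required inequality for rational $\lambda$. It holds on all of $\mathcal C_j$, since $\langle\xi,\cdot\rangle$ is linear there.
\end{proof}

\noindent{\it Proof of Theorem~\ref{T:1}.} We begin with (2), and assume that $M_1$ is semisimple. Then $N=0$ at $a_1$, so the form \eqref{E:form} has at most a simple pole for \emph{every} $\tau\in\ft_1$ with $\ex(\tau)=s_1$. Take any $E(\tau_1,\ldots,\tau_m)$ and apply Lemma~\ref{L:mod} at $a_1$, with $T=T_1$ and $e=e_{\tau_1}$. The result is a trivial logarithmic extension.

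For (1) and (3), let $L$ be a minimal Levi subgroup of $G$ containing $H$, possibly $G$ itself. Then $H$ lies in no proper Levi subgroup of $L$. Suppose that $\rho$ is not Fuchsian. It is then not Fuchsian for $L$ either, so Proposition~\ref{P:fixed}, applied to $L$, gives a vector $\xi\neq0$. After scaling, $\xi$ is represented by a cocharacter of $L$.

Each cone $\mathcal C_j$ contains the real span of the central cocharacters of $Z_L(s_j)^\circ$. By Lemma~\ref{L:lin}, the vector $\xi$ has a representative $\xi^{(j)}$ in $Z_L(s_j)^\circ$. Being nonnegative on this subspace, $\xi^{(j)}$ is orthogonal to it. So $\xi^{(j)}$ takes values in the derived subgroup of $Z_L(s_j)^\circ$, and hence in that of $G_{s_j}$. The limit of $M_j$ along $\xi^{(j)}$ has semisimple part $s_j$, and thus $M_j$ is $\xi^{(j)}$-balanced. Any two representatives of $\xi$ are conjugate under the unipotent radical of $P_\xi$, and such a conjugation also conjugates the limit of $M_j$. Hence all the $M_j$ are balanced for one and the same nontrivial cocharacter. This proves (3).

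The argument also shows that $\xi$ is not central in $L$, so $H$ lies in a proper parabolic subgroup of $L$. If the Zariski closure of $H$ were reductive, it would lie in a Levi factor of this subgroup by Mostow's theorem. This contradicts the choice of $L$ and proves (1). \hfill$\Box$

\vskip1mm

The closed orbits in $G^{m-1}$ are those of the representations whose image has reductive Zariski closure \cite{Rich}. Part (1) therefore gives the following.

\begin{cor}
The monodromy map from the space $\fg^{m-1}$ of systems \eqref{E:F} to the character variety $G^{m-1}/\!\!/G$ is surjective.
\end{cor}

\section{The set of counterexamples}\label{S:C}

\noindent{\bf \ref{S:C}.1. An obstruction.} We will use the following facts from \cite{St}. An element $su$ is regular in $G$ if and only if $u$ is regular in $G_s$, and a regular unipotent element lies in a unique Borel subgroup. The regular elements form an open subset of $G$, which meets $sU$ for every $s\in T$. A regular element lies in only finitely many Borel subgroups, and hence in only finitely many parabolic subgroups.

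For a dominant cocharacter $\xi\in X_*(T)$, put
$$T_\xi=\{s\in T\mid\xi\text{ lies in the real span of the coroots of }\Phi_s\}.$$
We call $s\in T_\xi$ \emph{obstructed} if no $\tau\in\ft$ with $\ex(\tau)=s$ is annihilated by all those irreducible components of $\Phi_s$ that are not orthogonal to $\xi$. The next proposition adapts the degree argument behind Bolibrukh's counterexamples \cite{AB}.

\begin{prop}\label{P:neg}
Suppose that each $M_j$ is regular and is conjugate under $P_\xi$ to an element of $s_jU$, where $s_j\in T_\xi$. If $s_1$ is obstructed, then $\rho$ is not Fuchsian, whatever the position of the poles.
\end{prop}

\begin{proof}
Let $(T',B',\tau)$ be an admissible triple for $M_j$. We claim that $\langle\xi,\re\tau\rangle\geq0$, with strict inequality for $j=1$.

Conjugation by $P_\xi$ does not change this number, so we may assume that $M_j=s_ju$ with $u\in U\cap G_{s_j}$. Since $u$ is regular in $G_{s_j}$, we have $B'=B\cap G_{s_j}$. Conjugating $T'$ and $\tau$ by the unipotent radical of $B'$, we may also assume that $\tau\in\ft$.

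The vector $\xi$ is dominant for $\Phi_{s_j}$ and lies in the span of its coroots. Hence
$$\langle\xi,\re\tau\rangle=\sum_\beta c_\beta\,\beta(\tau),$$
where $\beta$ runs over the simple roots of $\Phi_{s_j}$ and all $c_\beta\geq0$. Moreover, $c_\beta>0$ whenever the component containing $\beta$ is not orthogonal to $\xi$. As all $\beta(\tau)\geq0$, the claim follows.

By \S2.2 and Proposition~\ref{P:deg}, every logarithmic extension has a reduction of positive $\xi$-degree. So none of them is trivial.
\end{proof}

Such representations exist whenever $s\in T_\xi$ is obstructed. Indeed, the variety
\begin{equation}\label{E:base}
\{(M_1,\ldots,M_m)\in sU\times s^{-1}U\times U^{m-2}\mid M_1\cdots M_m=1\}
\end{equation}
is isomorphic to $U^{m-1}$ and maps onto each factor. It therefore contains a tuple all of whose entries are regular.

\begin{thm}\label{T:class}
For a connected reductive group $G$, the following are equivalent:

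\noindent{\rm (i)} for every $\Sigma$, every representation $\pi_1(\Pl\setminus\Sigma)\to G$ is Fuchsian;

\noindent{\rm (ii)} the center $Z$ of $G$ is connected, and all simple factors of $G$ are of type $A_1$.
\end{thm}

\begin{proof}
Suppose first that $Z$ is connected. We claim that $\rho$ is Fuchsian if and only if its image in $G/Z$ is. One direction is clear. For the other, regard a system for $G/Z$ as having residues in $[\fg,\fg]$. Its monodromy in $G$ differs from $\rho$ by a homomorphism to the torus $Z$, and this is corrected by adding central residues with sum zero.

In particular, since the fundamental group is free, (i) holds for $\mathrm{PGL}_n$ if and only if it holds for $\mathrm{GL}_n$. By the results of Dekkers and Bolibrukh quoted in \S\ref{S:I}, this is the case exactly for $n\leq2$. The theorem follows when $Z$ is connected and all simple factors are of type $A$.

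In the remaining cases there is $s\in T\setminus Z^\circ$ such that $\Phi_s$ has the same rank as $\Phi$. If $Z$ is disconnected, take $s\in Z\setminus Z^\circ$. Otherwise, some simple root $\alpha$ has coefficient $k\geq2$ in the highest root of its component, and we take $s=\ex(\varpi_\alpha/k)$. Let $\xi$ be the sum of the positive coroots. Then $s\in T_\xi$, and no root is orthogonal to $\xi$. An element $\tau$ annihilated by $\Phi_s$ is central, so that $\ex(\tau)\in Z^\circ$. Hence $s$ is obstructed, and (i) fails by Proposition~\ref{P:neg} and \eqref{E:base}.
\end{proof}

\vskip1mm

\noindent{\bf \ref{S:C}.2. The constant $\kappa$.} From now on, $G$ is almost simple of rank $\ell$. For a nonzero $\xi\in X_*(T)$, let $d(\xi)=\dim G/P_\xi$, and let $r(\xi)$ be the least number of coroots whose real span contains $\xi$.

\begin{lemma}\label{L:kappa}
The minimum of $d(\xi)+r(\xi)$ is $\kappa$.
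\end{lemma}

\begin{proof}
In types $B_\ell$, $C_\ell$, $G_2$, $F_4$ and $E_8$, the least dimension of a nontrivial flag variety is $2\ell-1$, $2\ell-1$, $5$, $15$ and $57$, respectively. It is attained when $\xi$ is a suitable coroot, for which $r=1$.

In type $D_\ell$ with $\ell\geq4$, we always have $d\geq2\ell-2$, and a coroot has $d=4\ell-7>2\ell$. So $d+r\geq2\ell$, with equality for $\xi$ proportional to $(1,0,\ldots,0)$.

In type $E_6$ we have $d\geq21$, and in type $E_7$ we have $d\geq33$, unless $\xi$ is proportional to a conjugate of a minuscule coweight $\varpi$. In that case $d=16$ and $d=27$, respectively. Identify roots with coroots and give them square length $2$, so that $|\varpi|^2=4/3$ and $3/2$, respectively. Suppose that $\varpi$ lies in the span of a root subsystem. Its projection to each component is zero or minuscule. A minuscule projection has square length $1/2$ for $A_1$, $2/3$ for $A_2$, and $3/4$ or $1$ for $A_3$. Thus $4/3$ cannot be obtained in rank $\leq3$, and $3/2$ cannot be obtained in rank $\leq2$. On the other hand, the restrictions of the minuscule representations to $3A_2\subset E_6$ and $7A_1\subset E_7$ show that $\varpi$ lies in the span of a subsystem $2A_2$ and $3A_1$, respectively. The minima are therefore $16+4$ and $27+3$.

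In type $A_\ell$, view $\xi$ as a vector with $\ell+1$ coordinates of sum zero. Then $d$ is the number of pairs of unequal coordinates. Suppose that $z$ coordinates are zero and $k\geq2$ are not. If $z\geq1$, then
$$d+r\geq zk+(k-1)+1=2\ell+(z-1)(k-2)\geq2\ell.$$
If $z=0$, let there be $p$ coordinates of one sign and $q\geq p$ of the other. A set of coroots whose span contains $\xi$ defines a graph on the coordinates, and each of its components has sum zero. There are at most $p$ components, so $r\geq q$. Hence
$$d+r\geq pq+q=2\ell+(p-1)(q-2)\geq2\ell.$$
A coroot gives equality.
\end{proof}

\vskip1mm

\noindent{\bf \ref{S:C}.3. Proof of Theorem~\ref{T:2}.} Let $\xi\neq0$ be a dominant cocharacter. Put $P=P_\xi$, $L=Z_G(\xi)$, $d=d(\xi)$ and $r=r(\xi)$, and let $W_L$ be the Weyl group of $L$. For a closed subset $S\subset T$, define
$$\mathcal Y(S)=\bigcup_{p\in P}p\,SU\,p^{-1}.$$
This is the preimage of the image of $S$ under $P\to L\to L/\!\!/L=T/W_L$. Indeed, an element of $L$ with semisimple part $s\in T$ is conjugate under $Z_L(s)^\circ$ to an element of $sU$. The fibers of this map have dimension $\dim P-\ell$ by \cite{St}. So $\mathcal Y(S)$ is closed, and its codimension in $P$ equals that of $S$ in $T$. It is irreducible if $S$ is.

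\vskip1mm

{\it The lower bound.} The set $T_\xi$ is a finite union of subgroups of $T$, each of codimension at least $r$. The $\xi$-balanced elements form the set $\mathcal Y(T_\xi)$. By Theorem~\ref{T:1}(3), every non-Fuchsian representation lies in one of the sets $G\cdot\mathcal Y(T_\xi)^{m-1}$, where $G$ acts by simultaneous conjugation. As $\xi$ varies, only finitely many such sets occur. Each is closed, because $G/P$ is complete, and has codimension at least
$$(m-1)(d+r)-d=(m-2)(d+r)+r\geq\kappa(m-2)+1.$$

\vskip1mm

{\it The upper bound.} Let $G$ be as in part (2). Choose a dominant $\xi$ with $d+r=\kappa$; in type $B_\ell$, take $\xi$ proportional to $(1,0,\ldots,0)$. We first find $s\in T\setminus\{1\}$ such that $\Phi_s$ has rank $\ell$ and none of its components is orthogonal to $\xi$. Any such $s$ is obstructed.

If $G$ is not adjoint, we take a nontrivial central element. For the adjoint groups of types $B_\ell$, $G_2$, $F_4$, $E_7$ and $E_8$, we take $s$ with $\Phi_s$ of type $D_\ell$, $A_2$, $B_4$, $A_7$ and $D_8$, respectively. These systems are irreducible except for $D_2$, and neither component of $D_2$ is orthogonal to $(1,0)$. For the adjoint group of type $E_6$, we take $\Phi_s$ of type $A_1+A_5$, with the component $A_1$ not orthogonal to $\xi$. The component $A_5$ is not orthogonal to $\xi$ either, since $\xi$ is not proportional to a coroot.

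Next, choose roots $\beta_1,\ldots,\beta_r$ such that the span of their coroots contains $\xi$, and let $S=(\bigcap\ker\beta_k)^\circ\subset T_\xi$. Let $\mathcal X$ be the set of tuples
$$(M_1,\ldots,M_m)\in\mathcal Y(\{s\})\times\mathcal Y(\{s^{-1}\})\times\mathcal Y(S)^{m-2}$$
with regular entries and product $1$. By Proposition~\ref{P:neg}, none of these tuples is Fuchsian. By \eqref{E:base}, the set $\mathcal X$ is nonempty. It is open in a fiber of a morphism from an irreducible variety to $P$, so
$$\dim\mathcal X\geq2(\dim P-\ell)+(m-2)(\dim P-r)-\dim P.$$
The map $G\times^P\mathcal X\to G^{m-1}$ has finite fibers, because $M_1$ is regular. Its image consists of non-Fuchsian representations and has dimension $\dim\mathcal X+d$. Therefore
$$c(G,\Sigma)\leq(m-1)d+2\ell+(m-2)r-d=\kappa(m-2)+2\ell.$$

\vskip1mm

{\it The symplectic group.} Let $G=\mathrm{Sp}_{2\ell}$, and let $\xi$ be the coroot of the highest root $2\varepsilon$. Then $P$ is the stabilizer of a line, on which it acts by the character $\varepsilon$, and $d=2\ell-1$. Every $s\in T$ with $\varepsilon(s)=\pm1$ lies in $T_\xi$. If $\varepsilon(s)=-1$, then $s$ is obstructed, since $2\varepsilon(\tau)$ is an odd integer whenever $\ex(\tau)=s$.

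Let $\mathcal X$ be the set of tuples of regular elements of $P$ with product $1$ such that $\varepsilon(M_1)=\varepsilon(M_2)=-1$ and $\varepsilon(M_j)=1$ for $j\geq3$. None of them is Fuchsian, by Proposition~\ref{P:neg}. Taking $s=-1$ in \eqref{E:base}, we see that $\mathcal X$ is nonempty. It is open in a product of $m-1$ cosets of $\ker\varepsilon\subset P$, so its dimension is $(m-1)(\dim P-1)$. As before, we conclude that
$$c(G,\Sigma)\leq(m-1)(d+1)-d=2\ell(m-2)+1.$$
This equals the lower bound, and the proof is complete. \hfill$\Box$

\end{document}
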